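\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\rr}{\mathsf r}
\newcommand{\K}{\mathsf K}
\newcommand{\D}{\mathsf D}
\newcommand{\ep}{\epsilon}
\newcommand{\op}{\operatorname}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Cp}{\operatorname{Cap}}

\title{Random walk on random planar maps:\\ resistance asymptotics and estimates of exact order}
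\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider simple random walk on the uniform infinite planar triangulation (UIPT), on infinite maps decorated by a spanning tree, a bipolar orientation or a Schnyder wood, and on mated-CRT maps. Gwynne and Miller estimated the Green's function, resistance, return probability and displacement on these maps up to polylogarithmic factors. We remove these factors. The Green's function at time $n$ and the resistance to distance $r$ are asymptotic in probability to constant multiples of $\log n$ and $\log r$. The return probability is of order $1/n$. On the UIPT the displacement is of order $n^{1/4}$. The main step is a homogenization theorem: each of these maps has a deterministic, isotropic effective conductivity.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Large random planar maps are fractal as metric spaces, but as electrical networks they should resemble the Euclidean plane. Gwynne and Miller \cite{GM} proved this up to polylogarithmic factors for the following infinite rooted maps $(M,\rho)$. We list each with its Liouville quantum gravity (LQG) parameter $\gamma$.
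\begin{enumerate}
\item The UIPT of type II ($\gamma=\sqrt{8/3}$).
\item The infinite spanning-tree-weighted map ($\gamma=\sqrt2$).
\item The uniform infinite bipolar-oriented map ($\gamma=\sqrt{4/3}$), and the other bipolar-oriented maps of \cite{KMSW} whose face degrees have an exponential tail.
\item The uniform infinite Schnyder-wood-decorated triangulation ($\gamma=1$).
\item The mated-CRT map, for any $\gamma\in(0,2)$.
\end{enumerate}
They bounded the Green's function at time $n$ by a power of $\log n$, and the resistance to distance $r$ by a power of $\log r$. They predicted that the true orders are $\log n$ and $\log r$, and proved this for the mated-CRT map. Their work and that of Lee \cite{Lee} give the return probability $1/n$ up to powers of $\log n$. Their work and that of Gwynne and Hutchcroft \cite{GH} give the displacement $n^{1/4+o(1)}$ on the UIPT, with the exponent conjectured by Benjamini and Curien \cite{BC}.

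We prove the prediction of \cite{GM} for all of these maps, in the stronger form of an asymptotic equivalence. We also find the exact order of the return probability and, on the UIPT, of the displacement.

Scaling limits of the walk are known for some models. For the mated-CRT map see \cite{GMS21,BG}. Holden \cite{Hol} recently proved convergence to Brownian motion, modulo time change, on spanning-tree-weighted maps with boundary, and proposed the other models above as a future direction. The preprints \cite{OAI} obtain convergence to Liouville Brownian motion on finite tree-weighted and FK--Ising maps, and convergence of the heat trace for the latter. For circle packings of uniform triangulations see \cite{HWWM}. We use none of these results. To our knowledge, even the orders of magnitude below were not known for the maps 1, 3 and 4.

\subsection{Main results}

Throughout, $(M,\rho)$ is one of the maps above and $X$ is simple random walk on $M$. We write $\mathbf P_v$ for its law given $M$ when started at $v$, and $p_n(\cdot,\cdot)$ for its transition probabilities. Let $\Gr_n$ be the expected number of visits to $\rho$ before time $n$ under $\mathbf P_\rho$. Let $\cB_r$ be the graph-distance ball of radius $r$ about $\rho$. For a set $B$ of vertices, $\vol(B)=\sum_{v\in B}\deg v$ and $\tau_B$ is the exit time from $B$. We write $\cR$ for effective resistance, and $d_\gamma$ for the exponent in $\#\cB_r=r^{d_\gamma+o(1)}$ \cite{DG}; recall that $d_{\sqrt{8/3}}=4$.

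\begin{thm}\label{thm-green}
There is a deterministic $\sigma\in(0,\infty)$, depending on the model, such that, in probability,
\[
\frac{\Gr_n}{\deg(\rho)\log n}\longrightarrow\frac1{\pi\sigma(4-\gamma^2)}
\qquad\text{and}\qquad
\frac{\cR(\rho\leftrightarrow\cB_r^c)}{\log r}\longrightarrow\frac{d_\gamma}{\pi\sigma(4-\gamma^2)}.
\]
\end{thm}

The constant $\sigma$ is the effective conductivity of $M$; see Proposition~\ref{prop-hom}. We say that positive random variables $Y_n$ are \emph{of order} $y_n$ if $\log(Y_n/y_n)$ is tight as $n\to\infty$.

\begin{thm}\label{thm-return}
The return probability $p_{2n}(\rho,\rho)$ is of order $1/n$.
\end{thm}

\begin{thm}\label{thm-exit}
For each $\ep>0$ there is $A$ such that, for all large $n$, the following holds with probability at least $1-\ep$. Every vertex set $B$ with $\vol(B)\le n$ satisfies
\[
\mathbf E_\rho[\tau_B]\le An\qquad\text{and}\qquad \mathbf P_\rho[X_n\in B]\le A\sqrt{\vol(B)/n}.
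\]
\end{thm}

\begin{thm}\label{thm-uipt}
On the UIPT, $\op{dist}(\rho,X_n)$ and $\max_{k\le n}\op{dist}(\rho,X_k)$ are of order $n^{1/4}$. Both $\tau_{\cB_r}$ and $\mathbf E_\rho[\tau_{\cB_r}]$ are of order $r^4$.
\end{thm}

We do not compute $\sigma$, and we do not prove almost sure convergence in Theorem~\ref{thm-green} or a limit law in Theorems~\ref{thm-return} and~\ref{thm-uipt}. As in \cite{GM}, quadrangulations are not covered.

\subsection{Outline}

Following \cite{GHS20,GM}, we embed $M$ in the plane by coupling its encoding walk with the Brownian motion that encodes an LQG surface. The logarithms in \cite{GM} come from using the worst coupling error everywhere. Section~\ref{sec-coupling} builds a stationary coupling in which the error on an interval depends only on the length of that interval.

Resistances depend on the error at Lebesgue-typical points, whereas the coupling controls it at points typical for the LQG measure. Section~\ref{sec-discs} passes from one to the other by mass transport and an explicit change of measure. Using a stationary coupling in this way is an idea of Holden \cite{Hol}, who builds one for finitely supported steps and transfers it to the $0$-quantum cone, following \cite{GMS21}. Our coupling is a different variant of the dyadic scheme of \cite{KMT}, and our estimates stay on the $\gamma$-quantum cone.

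Section~\ref{sec-hom} proves homogenization. Independence of the steps makes every subsequential limit of the energy a multiple of the Dirichlet integral, and subadditivity shows that the multiple is unique. Here we borrow the methods of Dal Maso and Modica \cite{DM} and the blow-up argument of Fonseca and M\"uller \cite{FM}. Section~\ref{sec-proofs} deduces the theorems, using random paths as in \cite{GM}.

\section{Preliminaries}

\subsection{Basic notation}

Constants $c,C>0$ may change from line to line. We write $B_r(w)$ for a Euclidean disc, $B_r=B_r(0)$, and $|E|$ for the area of $E\subset\C$. For a function $f$ on the vertices, $|\nabla f(e)|$ is its increment along $e$ and $\cE(f)=\sum_e|\nabla f(e)|^2$. The effective conductance is $\Cp=1/\cR$.

\subsection{Maps built from tiles}

Let $(\xi_t)_{t\in\Z}$ be i.i.d.\ centered steps in $\Z^2$ with an exponential moment and correlation $-\cos(\pi\gamma^2/4)$. Let $\cZ=(\cZ^1,\cZ^2)$ be the walk with $\cZ_t-\cZ_{t-1}=\xi_t$. Define a graph $\cH$ on $\Z$ by joining $s<t$ if $t=s+1$, or if
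\[
\min_{[s,t-1]}\cZ^i>\max(\cZ^i_{s-1},\cZ^i_t)\quad\text{for some }i.
\]
In the second case we call the two steps \emph{matched}.

\begin{defn}\label{def-tiles}
Attach to each $t$ a finite graph without isolated vertices, determined by $\xi_t$, with $n_t\le C_0(1+|\xi_t|)$ edges. Some of these edges are said to be \emph{owned} by $t$. For each edge $s<t$ of $\cH$, identify some vertices and edges of the two graphs, including at least one pair of vertices, by a rule depending only on $(\xi_s,\dots,\xi_t)$. Let $M$ be the quotient and let the \emph{tile} $\K_t$ be the image of the $t$-th graph. The root is a specified vertex of $\K_0$. We call $M$ a \emph{tiled map} if tiles are connected, each edge has one owner and lies in at most $C_0$ tiles, and $\max_{v\in\K_0}\deg v$ has an exponential tail.
\end{defn}

For an interval $I$, let $M_I$ be the quotient formed using only times in $I$; it is determined by the steps in $I$. Let $\cE_I$ be the energy of the edges owned by times in $I$. Let $\psi(t)\in\K_t$ be the root after shifting time by $t$, and let $V_N$ be the set of vertices of tiles with $|t|\le N$. A vertex $v$ lies in at most $C_0\deg v$ tiles, and $\EE[\vol(V_N)]\le C(N+1)$.

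The first four families are tiled maps, through the bijections reviewed in \cite[Section 3]{GHS20}.
\begin{itemize}
\item \emph{Spanning trees.} The steps are $(\pm1,0),(0,\pm1)$. The tile $\K_t$ is the edge that the contour of the tree follows or crosses at step $t$. Consecutive tiles share the current vertex. Matched steps have the same edge, owned by the earlier one.
\item \emph{UIPT} \cite{BHS}. There is an active edge $e_t$, owned by $t$. A step $(1,0)$ or $(0,1)$ adds a triangle with sides $e_{t-1}$, $e_t$ and a new frontier edge; this triangle is $\K_t$. A step $(-1,-1)$ identifies $e_{t-1}$ and $e_t$ with the frontier edges of its two matches, in an order determined by which match came first. Then $\K_t=e_{t-1}\cup e_t$.
\item \emph{Bipolar orientations} \cite{KMSW}. Again $t$ owns an active edge $e_t$. A step $(1,-1)$ passes to the next edge, and a step $(-i,j)$ adds a face with sides of lengths $i+1$ and $j+1$. The tile consists of $e_{t-1}$, $e_t$ and this face, if there is one. Matched tiles share a side of a face.
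\item \emph{Schnyder woods.} The map is a bipolar-oriented map with steps $(1,-1)$ and $(-i,1)$ whose faces are triangulated by chords. The chords of a face belong to its tile.
\end{itemize}
In each case the root degree has an exponential tail \cite[Section 1.3]{GM}. Every vertex is $\psi(t)$ for some $t$ (or, in the UIPT, the other endpoint of some $e_t$). So stationarity gives the same tail for all vertices of $\K_0$. Our theorems are unaffected by an absolutely continuous change in the law of $(M,\rho)$. The mated-CRT map is treated in Remark~\ref{rem-crt}.

\subsection{Liouville quantum gravity and the mated-CRT map}

Let $Z$ be a two-sided Brownian motion with the covariance of $\cZ$. After rescaling its coordinates, $Z$ is the boundary length process of a $\gamma$-quantum cone $(\C,h,0,\infty)$ decorated by an independent whole-plane space-filling SLE$_{16/\gamma^2}$ curve $\eta$. The curve is parametrized by the LQG measure $\mu_h$, with $\eta(0)=0$. We use the following facts; see \cite[Theorems 1.9 and 1.11]{DMS}.
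\begin{itemize}
\item $Z$ determines $(h,\eta)$ modulo rotation and scaling, and this commutes with time shifts. We choose the rotation uniformly and independently.
\item The increments of $Z$ along a segment of $\eta$ are determined by that segment and the field near it.
\item Write $s\approx t$ if $Z^i_s=Z^i_t=\min_{[s,t]}Z^i$ for some $i$. Then $\eta$ identifies exactly the times related by chains of such pairs.
\item The curve tends to $\infty$, visits almost every point once, and never enters the interior of a region it has filled. The sets $\partial\eta([s,t])$ have zero area.
\end{itemize}
The \emph{mated-CRT map} $\cG$ joins $x,y\in\Z$ if $s\approx t$ for some $s\in[x-1,x]$ and $t\in[y-1,y]$. The \emph{cell} of $x$ is $H_x=\eta([x-1,x])$. Adjacent cells intersect, and the cells meeting a compact connected set span a connected subgraph of $\cG$.

Put $Q=2/\gamma+\gamma/2$ and $a=Q-\gamma$. Let $Y_s=h_{e^s}(0)+Qs$, where $h_r$ denotes the circle average. For $b>0$ let
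\[
\rr_b=\exp\big(\inf\{s:Y_s=\gamma^{-1}\log b\}\big).
\]
Define $\rr_b(x)$ in the same way with circles centered at $\eta(x)$. If we scale space by $\rr_b^{-1}$ and mass by $b^{-1}$, the law of $(h,\eta)$ does not depend on $b$.

Outwards from $\log\rr_b$, the increments of $Y$ form a Brownian motion with drift $a$. Inwards, the increments of $-Y$ form an independent Brownian motion with drift $a$ observed from its last zero. This is the usual description of the cone, re-anchored by Williams' decomposition \cite{Wil}. The lateral part $h-h_{|\cdot|}(0)$ and the unparametrized curve are scale invariant and independent of $Y$. Moreover $\mu_h(dw)=e^{\gamma Y_{\log|w|}}\mathsf m(dw)$, where $\mathsf m$ is a scale-invariant measure determined by the lateral part. Fix $p_0\in(1,4/\gamma^2)$. The $\mathsf m$-mass of an annulus has a $p_0$-th moment. A disc of radius $s$ in $B_1\setminus B_{1/2}$ has all negative moments of its mass, each bounded by a power of $1/s$ \cite{RV}.

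Let $\cF_b$ be generated by the inward part of $Y$, the lateral part and the unparametrized curve, all rescaled by $\rr_b$, and by the auxiliary variables $\omega$ of Section~\ref{sec-coupling}. It is independent of the outward part of $Y$.

\begin{lem}\label{lem-lqg}
\begin{enumerate}
\item[(a)] $\EE[\mu_h(B_{\rr_b})^{p_0}]\le Cb^{p_0}$.
\item[(b)] For each $k$ there is $q>0$ such that, with probability $1-O((t/b)^k)$, every segment of $\eta$ in $B_{\rr_b}\setminus B_{\rr_b/2}$ of mass at most $t$ has diameter at most $(t/b)^q\rr_b$. In particular $\PP[\eta([-t,t])\not\subset B_{\rr_b}]\le C_k(t/b)^k$ for all $k$. Both events belong to $\cF_b$.
\item[(c)] Sample $\eta$ independently of the scale. With probability $1-O(R^{-c})$, when run from $0$ in either direction, it does not return to $\overline{B_1}$ after leaving $B_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $b=1$ and $\rr_1=1$. We have $Y_s\le0$ for $s\le0$, and $\sup_{s\le-i}Y_s\le-ai/2$ except with probability $Ce^{-ci}$. Minkowski's inequality over annuli gives (a).

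By \cite[Proposition 3.4 and Remark 3.9]{GHM}, for fixed $\zeta\in(0,1)$ every segment in $B_1$ of diameter at least $s^{1-\zeta}$ contains a disc of radius $s$, except with probability decaying faster than any power of $s$. Take $\zeta=1/2$ and $s=t^{2q}$. The minimum of $Y$ on $[-1,0]$ has a Gaussian tail. So negative moments and a union bound over a grid show that, for small $q$, all discs of radius $s$ in the annulus have mass greater than $t$ with probability $1-O(t^k)$. This gives (b).

For (c), parametrize $\eta$ by area. By \cite[Proposition 6.2]{HS}, it covers $B_2$ during $[-R,R]$ with probability $1-O(R^{-c})$. By the estimate from \cite{GHM} and scaling, it is very unlikely to leave $B_R$ during that time.
\end{proof}

\section{Coupling with the mated-CRT map}\label{sec-coupling}

\subsection{A stationary coupling}

Fix a small $\delta>0$. Choose uniformly a nested family of partitions of $\Z$ into \emph{blocks} of $\ell$ consecutive integers, $\ell=1,2,4,\dots$. Its law is shift invariant. Let $I_\ell(x)$ be the block of length $\ell$ containing $x$. Write $\cZ(I)$ and $Z(I)$ for the increments over $[\min I-1,\max I]$.

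\begin{prop}\label{prop-coupling}
There is a shift-invariant coupling of the increments of $\cZ$ and $Z$ with auxiliary variables $\omega$, which include the blocks and are independent of $Z$, and a notion of \emph{bad} block, with the following properties. Whether $I$ is bad depends only on $\omega$ and the increments of $Z$ within $I$. The probability that $I_\ell(0)$ is bad decays faster than any power of $\ell$. All blocks shorter than a large constant are bad. Call $I$ \emph{good} if it is contained in no bad block. If $I$ is good and has length $\ell$, then with $\Delta=\ell^\delta$:
\begin{enumerate}
\item[(G1)] Within $I$, the steps of $\cZ$ and the oscillations of $Z$ over unit intervals are at most $\Delta$. The increments of $\cZ$ and $Z$ over any subinterval differ by at most $\Delta$.
\item[(G2)] Run a coordinate of $\cZ$ or $Z$ forwards or backwards within $I$ from any integer time, until it has dropped by $10\Delta$. At most $\Delta^2$ unit intervals contain a time at which it equals its running minimum.
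\item[(G3)] No vertex of $M_I$ lies in more than $\Delta$ tiles.
\end{enumerate}
\end{prop}

Put $\zeta=\delta/100$. For the construction we change coordinates so that the covariance is the identity. The local limit theorem of Richter \cite{Ric} states that, for attainable $y$ with $|y|\le n^{1/2+\zeta'}$ and $\zeta'<1/6$,
\begin{equation}\label{eq-llt}
\PP[\cZ_n-\cZ_0=y]=\frac{\text{const}}n\,e^{-|y|^2/2n}\big(1+O(n^{-1/2+3\zeta'})\big).
\end{equation}

\begin{lem}\label{lem-split}
Let $n$ be large, let $|y|\le(2n)^{1/2+\zeta}$ be attainable in $2n$ steps, and put $\mathcal Q=[-n^{2\zeta},n^{2\zeta}]^2$. The sum $y'$ of the first $n$ steps, conditioned on the total $y$, can be generated from a standard Gaussian vector $W$ and independent uniform variables $U,U'$ as follows. On $\{W\in\mathcal Q,\ U>e^{-n^\zeta}\}$, it is a function of $W$, and
\[
|y'-y/2-\sqrt{n/2}\,W|\le n^{7\zeta}.
\]
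The preimage of each value under this function has area at most $C/n$. It has area at least $c/n$ for attainable values with $(y'-y/2)/\sqrt{n/2}\in\frac12\mathcal Q$.
\end{lem}

\begin{proof}
Add to $y'$ a uniform point of a fundamental cell of the lattice, subtract $y/2$, and divide by $\sqrt{n/2}$. Call the result $W'$; it determines $y'$. By \eqref{eq-llt}, the law of $W'$ conditioned on $\mathcal Q$ has density $1+O(n^{-1/2+6\zeta})$ relative to the Gaussian conditioned on $\mathcal Q$. By Bernstein's inequality and \eqref{eq-llt}, $\PP[W'\notin\mathcal Q]\le e^{-n^\zeta}$.

Transport the second conditioned law to the first by matching quantiles of the first coordinate, and then conditional quantiles of the second. If $F$ is the distribution function of a Gaussian truncated to a large symmetric interval, then $\log(F/(1-F))$ has derivative bounded below. So this transport moves points by $O(n^{-1/2+6\zeta})$. The Gaussian density on $\mathcal Q$ varies by a bounded factor over such distances, which gives the area bounds. Use the transport on the event in the statement. That event has probability at most $\PP[W'\in\mathcal Q]$, so on its complement we can use $U'$ to sample the remaining mass.
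\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-coupling}]
Let $J$ be a block of length $2n$ with left half $J'$. Write $Z(J')=Z(J)/2+\sqrt{n/2}\,W_J$; the $W_J$ are independent standard Gaussians. Give $J$ independent marks: a standard Gaussian $G_J$ and uniforms $U_J,U'_J$. The blocks and marks form $\omega$. Given $\cZ(J)$, generate $\cZ(J')$ by Lemma~\ref{lem-split} with
\[
W=\sqrt{1-s_n^2}\,W_J+s_nG_J,\qquad s_n=n^{-1/2+10\zeta}.
\]
Where the lemma does not apply, use $U'_J$ to sample from the conditional law. (The noise $G_J$ is needed only for Lemma~\ref{lem-contig}.) Iterating within a block $I$ turns a value $y$ of $\cZ(I)$ into a sequence of steps $\Psi_I(y)$. For each fixed $y$, this has the law of the steps conditioned on their sum.

Call $J$ \emph{unusual} if it is shorter than a large constant, if $U_J\le e^{-n^\zeta}$, or if one of $|W_J|$, $|G_J|$, $|Z(J)|/\sqrt{2n}$ exceeds $n^\zeta/4$. Put $D_J=\cZ(J)-Z(J)$. If $J$ is not unusual and Lemma~\ref{lem-split} applies, then each half $J''$ of $J$ satisfies
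\begin{equation}\label{eq-rec}
D_{J''}=\tfrac12D_J\pm2^{-1/2}n^{10\zeta}G_J+O(n^{7\zeta}).
\end{equation}

Start at blocks of length $T$, with sums independent of $(Z,\omega)$. Their errors are at most $T^{1/2+\zeta}/2$ with probability tending to one. Suppose no block containing $J$ is unusual. By downward induction, Lemma~\ref{lem-split} applies at each stage, and the error on a block of length $\ell$ in this chain is at most $C\ell^{11\zeta}+\ell T^{\zeta-1/2}/2$.

Let $T\to\infty$ and take a subsequential limit in law. The law of $(Z,\omega)$ is fixed and the steps are discrete. So the limit retains shift invariance, the recursion, and the independence of $G_J$ from $Z$, $\cZ(J)$ and the rest of $\omega$. In the limit, a block of length $\ell$ that lies in no unusual block has error at most $C\ell^{11\zeta}$, and its sum is at most $\ell^{1/2+\zeta}$.

Call a sequence of $\ell$ steps \emph{forbidden} if it has a step larger than $\ell^{\delta/4}$ or violates (G2) or (G3). This has probability at most $Ce^{-\ell^{\delta/5}}$. For (G2), note that each visit to the running minimum is followed by a drop of at least one with probability bounded below. Declare a block $I$ of length $\ell$ bad if any of the following occurs:
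\begin{itemize}
\item $\ell$ is below a large constant, or some $J\subset I$ of length at least $\ell^{\delta/4}$ is unusual;
\item $Z$ violates (G2), or oscillates by more than $\ell^{\delta/4}$ on a unit interval of $I$;
\item $\Psi_I(y)$ is forbidden for some attainable $y$ with $|y|\le\ell^{1/2+\zeta}$.
\end{itemize}
By \eqref{eq-llt} and a union bound over $y$, the last event has probability at most $C\ell^3e^{C\ell^{2\zeta}-\ell^{\delta/5}}$. The first two also have superpolynomially small probability. A good block satisfies (G2), (G3) and the first part of (G1). For the rest of (G1), split a subinterval into $O(\log\ell)$ blocks of length at least $\ell^{\delta/4}$ and two pieces of length $O(\ell^{\delta/4})$.
\end{proof}

\subsection{Comparison within a good block}

Call $x$ \emph{$\ell$-deep} if $I_\ell(x)$ is good and contains the $\cG$-ball of radius $\ell^{10\delta}$ about $x$.

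\begin{lem}\label{lem-local}
Let $I$ be good, of length $\ell$, and put $\Delta=\ell^\delta$.
\begin{enumerate}
\item[(a)] Points of $I$ adjacent in one of $\cG,\cH$ are joined in the other by a path in $I$ of length at most $\Delta^3$.
\item[(b)] If $x\in I$ is $\ell$-deep and $\K_y$ shares a vertex with $\K_x$, then $\op{dist}_\cG(x,y)\le\Delta^4$.
\item[(c)] If $x\in I$ is $\ell$-deep and $\op{dist}_\cG(x,s)\le\Delta^4$, then $x$ and $s$ are joined by an $\cH$-path within $\cG$-distance $\Delta^{10}$ of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s<t-1$ be adjacent in one graph. By (G1), a coordinate of the other process is within $3\Delta$ of its minimum over $[s,t-1]$ at both ends of that interval. Follow its running minima forwards from $s$, and backwards from $t-1$, to a time of this minimum. Successive running minima of $\cZ^i$ are at $\cH$-distance at most two. Successive unit intervals containing running minima of $Z^i$ are $\cG$-adjacent. Now (G2) gives (a), and (c) follows by applying (a) twice.

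The same argument shows that a point of $I$ with an $\cH$-neighbor outside $I$ is within $\cG$-distance $\Delta^3$ of $I^c$: follow the running minima of $Z^i$ out of $I$. For (b), the tiles containing a given vertex of $M_I$ form an $\cH$-connected set of size at most $\Delta$. If it contains $x$, it lies within $\cG$-distance $\Delta^4$ of $x$. Hence it has no $\cH$-neighbor outside $I$, and the vertex undergoes no further identifications in $M$.
\end{proof}

\begin{remark}\label{rem-crt}
When $M=\cG$, put $\cH=\cG$, let $\K_x$ be the star of $x$, let each edge be owned by its smaller endpoint, and let $M_I$ be the induced subgraph. No coupling is needed. Call a block of length $\ell$ bad if it is short or if some vertex has more than $\ell^\delta$ edges within it. Lemma~\ref{lem-local} is then immediate. The rest of the paper applies with the increments of $Z$ in place of the steps.
\end{remark}

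\section{Embedding the map}\label{sec-discs}

\subsection{From LQG-typical to Lebesgue-typical points}

The Laplace transform of a hitting time, together with $\sqrt{a^2+4}-a=\gamma$, gives $\EE[(\rr_b/\rr_{b'})^2]=b/b'$ for $b'\ge b$. So for integers $n\ge0$ we can define a probability measure by
\[
d\PP_{b,n}=e^n(\rr_b/\rr_{be^n})^2\,d\PP,\qquad\text{and we put}\quad \PP_b^*[A]=\sup_{n\ge0}\PP_{b,n}[A].
\]
Note that $\PP_{b,0}=\PP$. Let $d_x=\max_{w\in H_0}|\eta(x)-w|$.

\begin{lem}\label{lem-tilt}
\begin{enumerate}
\item[(a)] If $b'\ge b$ and $A\in\cF_{b'}$, then $\PP^*_b[A]\le e(b'/b)\PP[A]$.
\item[(b)] For $b'\ge b$ and $L\ge1$, we have $\PP_b^*[\,|\eta(y)|\le L\rr_{b'}\text{ for some }|y|\ge t\,]\le C_L(b'/t)^c$.
\item[(c)] Let $A_x$ be the shift by $x$ of an event $A$ of the coupling. For all $N\ge2$ and $b>0$,
\[
\EE\Big[\sum_{N\le|x|\le3N}1_{A_x}\min\Big(1,\frac{\rr_b(x)^2}{d_x^2}\Big)\Big]\le Cb\,\PP_b^*[A]^c.
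\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $r_j=\rr_{be^j}$. The pieces of $Y$ between $\log r_j$ and $\log r_{j+1}$ are independent. The density reweights each of the first $n$ pieces by a factor at most $e$, and $\cF_{b'}$ is independent of the pieces with $be^j\ge b'$. This gives (a).

The conditional law given $Y$ of the mass of $B_{r_{j+1}}\setminus B_{r_j}$ depends only on the $j$-th piece. Hence Lemma~\ref{lem-lqg}(a) and Minkowski's inequality give, for all $n$ and $k$,
\begin{equation}\label{eq-mass}
\|\mu_h(B_{r_k})\|_{L^{p_0}(\PP_{b,n})}\le Cbe^k.
\end{equation}

For (b), we may assume $b'=be^j$ and $t/b'$ large. Choose $k$ with $be^k$ comparable to $\sqrt{b't}$. On the event in (b), either $\mu_h(B_{r_k})\ge t$, or $\eta$ returns to $\overline{B_{Lr_j}}$ after leaving $B_{r_k}$. The first possibility is controlled by \eqref{eq-mass}. By Lemma~\ref{lem-lqg}(c), the second has probability at most $C_L\EE_{b,n}[(r_j/r_k)^c]$. This is exponentially small in $k-j$, since the pieces are independent.

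For (c), bound $d_x$ below by $|\eta(x)-\eta(u)|$, average over $u\in[-1,0]$, and shift time by $x$. The left side is then at most
\[
\EE\Big[1_A\int_{N/2\le|y|\le4N}\min\big(1,r_0^2/|\eta(y)|^2\big)\,dy\Big].
\]
Put $P=\PP_b^*[A]$, and let $n_0\ge0$ be minimal with $be^{n_0}\ge N$. We split the integral according to the location of $\eta(y)$. The disc $B_{r_0}$ contributes at most $CbP^{1-1/p_0}$, by H\"older's inequality. The complement of $B_{r_{n_0}}$ contributes at most $7Ne^{-n_0}P\le7bP$. For $n<n_0$, the shell $B_{r_{n+1}}\setminus B_{r_n}$ contributes at most
\[
e^{-n}\EE_{b,n}\big[\mu_h(B_{r_{n+1}})1_{A\cap F_n}\big]\le Cb\,\big(P\cdot\PP_{b,n}[F_n]\big)^{(1-1/p_0)/2},
\]
where $F_n$ is the event that $\eta(y)\in B_{r_{n+1}}$ for some $|y|\ge N/2$. By (b), $\PP_{b,n}[F_n]\le C(be^n/N)^c$, so the sum over $n$ is geometric.
\end{proof}

\subsection{A disc for each tile}

Place each vertex $v$ at $z(v)=\eta(x)$, where $\K_x$ is the first tile containing $v$.

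\begin{prop}\label{prop-discs}
If $\delta$ is small enough, there are $\alpha>0$, stationary finite scales $\ell(x)$, and discs $\D_x=B_{\varrho_x}(\eta(x))$ with the following properties.
\begin{enumerate}
\item[(a)] If $\K_x$ and $\K_y$ share a vertex, then $H_y\subset\D_x$. In particular $z(v)\in\D_x$ for $v\in\K_x$.
\item[(b)] Each compact connected $\Gamma\subset\C$ has an associated finite connected subgraph $\Gamma^M\subset M$, which is a union of tiles whose discs meet $\Gamma$. It contains every tile whose cell meets $\Gamma$, and every edge whose endpoints do not lie in one component of $\C\setminus\Gamma$.
\item[(c)] $n_x\le C\ell(x)$ and $\D_x\subset\eta([x-\ell(x),x+\ell(x)])$.
\item[(d)] With $q_x=n_x\min(1,\varrho_x^2/d_x^2)$, for all $N\ge2$ and $\ell\ge1$,
\[
\EE\Big[\sum_{N\le|x|\le3N}q_x1_{\ell(x)\ge\ell}\Big]\le C\ell^{-\alpha}.
\]
\item[(e)] Almost surely, $\varrho_x\le|\eta(x)|/100$ and $d_x\le2|\eta(x)|$ for all but finitely many $x$.
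\end{enumerate}
\end{prop}

\begin{proof}
Let $\theta\in(0,1/4)$ be small and put $\beta=10\delta$. Call $x$ \emph{$\ell$-regular} if:
\begin{enumerate}
\item[(R1)] $I_\ell(x)$ is good;
\item[(R2)] $I_\ell(x)$ contains all integers within $\sqrt\ell+1$ of $x$;
\item[(R3)] all cells within $\cG$-distance $4\ell^\beta$ of $x$ lie in the disc of radius $\rr_{\ell^\theta}(x)$ about $\eta(x)$;
\item[(R4)] $|\eta(y)-\eta(x)|>100\,\rr_{\ell^\theta}(x)$ for all real $y$ with $|y-x|\ge\sqrt\ell$.
\end{enumerate}
Let $\ell(x)$ be the smallest dyadic scale from which on $x$ is always regular, and let $\varrho_x=\rr_{\ell(x)^\theta}(x)$. If $x$ is $\ell$-regular, then $I_\ell(x)$ contains its $\cG$-ball of radius $4\ell^\beta$. So (a) follows from Lemma~\ref{lem-local}(b), and (c) from (G1) and (R4). In fact $n_x\le C\ell(x)^\delta$.

\emph{Proof of (d) and (e).} Put $b=(2\ell)^\theta$. We bound the $\PP_b^*$-probability that $0$ is not $\ell$-regular.

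For $\ell'\ge\ell$, the event that $I_{\ell'}(0)$ is bad or $\eta([-\ell',\ell'])\not\subset B_{\rr_{(\ell')^2}}$ belongs to $\cF_{(\ell')^2}$. It has superpolynomially small probability, so Lemma~\ref{lem-tilt}(a) handles (R1). Condition (R2) depends only on $\omega$ and fails with probability $O(\ell^{-1/2})$. For (R3), use Lemma~\ref{lem-lqg}(b) at level $\ell^\theta$, with $t=1$ and $k=1/\theta$. If $\beta<\theta q$, then outside an $\cF_b$-event of probability $O(1/\ell)$, a chain of $4\ell^\beta+1$ cells cannot cross the annulus. By Lemma~\ref{lem-tilt}(b), (R4) fails with probability $O(\ell^{-c/4})$.

The total is $O(\ell^{-c_1})$, with $c_1$ independent of $\theta$. In particular $\ell(x)<\infty$. By Lemma~\ref{lem-tilt}(c), the terms with $\ell(x)=2\ell$ contribute at most $C\ell^{\delta+\theta-cc_1}$ to (d). Choose $\theta$ small, then $\delta$ small, and sum over dyadic $\ell$.

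The second claim in (e) holds because $|\eta(x)|\to\infty$. If the first fails for a large $|x|$, then $q_x\ge c$, and $\ell(x)>|x|$ by (R4). By (d), $\sum_xq_x1_{\ell(x)>|x|}$ is almost surely finite. This proves (e).

\emph{Proof of (b).} Let $\ell_*(x)$ be the smallest $\ell$ for which $x$ is $\ell$-deep. We claim that
\begin{equation}\label{eq-margin}
\op{dist}_\cG(x,y)\le\ell_*(x)^\beta\quad\Longrightarrow\quad\ell_*(x)\le\ell(y).
\end{equation}
Otherwise $y$ is regular at scale $\ell_*(x)/2$, and this makes $x$ deep at that scale.

For every pair $(x,s)$ with $H_s\cap\Gamma\ne\emptyset$ and $\op{dist}_\cG(x,s)\le\ell_*(x)^{4\delta}$, take the $\cH$-path of Lemma~\ref{lem-local}(c). Let $\Gamma^M$ be the union of the tiles on these paths. If $y$ is on such a path, then $\op{dist}_\cG(y,s)\le2\ell(y)^\beta$ by \eqref{eq-margin}, so $\D_y\supset H_s$ meets $\Gamma$. Thus $\Gamma^M$ is finite by (e). It is connected, because the cells meeting $\Gamma$ are $\cG$-connected and any two adjacent ones form such a pair. Finally, the cells within $\cG$-distance $\ell_*(x)^{4\delta}$ of $x$ have connected union, and this union contains $z(v)$ for all $v\in\K_x$. So if an edge of $\K_x$ is as in (b), one of these cells meets $\Gamma$, and $\K_x\subset\Gamma^M$.
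\end{proof}

We record three consequences. By (a), a function $F$ on $\C$ satisfies
\begin{equation}\label{eq-lip}
\sum_{e\in\K_x}|\nabla(F\circ z)(e)|^2\le4n_x\varrho_x^2\op{Lip}(F;\D_x)^2.
\end{equation}
Next let $\Gamma$ be random and let $P_x$ be the probability that it meets $\D_x$. By (b) and Cauchy--Schwarz, the mean over $\Gamma$ of the oscillation of $f$ on $\Gamma^M$ is at most
\begin{equation}\label{eq-osc}
\Big(\sum_xn_xP_x^2\Big)^{1/2}\Big(\sum_{x:P_x>0}\ \sum_{e\in\K_x}|\nabla f(e)|^2\Big)^{1/2}.
\end{equation}
Finally, by (c), the discs with $\ell(x)\le\ell$ cover almost every point at most $2\ell+1$ times. So for any set $S$ of such times,
\begin{equation}\label{eq-overlap}
\sum_{x\in S}n_x\varrho_x^2\le C\ell^2\Big|\bigcup_{x\in S}\D_x\Big|.
\end{equation}

\begin{lem}\label{lem-weights}
Scale the plane so that $\rr_m=1$. For each $T,\ep>0$ there is $\ell$ such that, for all large $m$, with probability at least $1-\ep$,
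\[
\sum_{|x|\le Tm,\ \ell(x)>\ell}n_x\varrho_x^2\le\ep.
\]
The largest radius of a disc meeting a fixed compact set tends to $0$ in probability. The measures $\lambda_m=\sum_xn_x\varrho_x^2\delta_{\eta(x)}$ are tight for the vague topology, and their subsequential limits are absolutely continuous.
\end{lem}

\begin{proof}
Put $N=\lceil Tm\rceil$ and apply Proposition~\ref{prop-discs}(d) with the time origin moved to $2N$. The distances $d_x$ are then at most $\op{diam}\eta([-3N,3N])$, which is tight. When the sum in (d) is less than one, no term is truncated, so we obtain the first claim. By (e), when $T$ is large it is unlikely that a disc with $|x|>Tm$ meets a given compact set. The discs with $\ell(x)\le\ell$ are small by (c) and the continuity of $\eta$. The last claim follows from \eqref{eq-overlap}.
\end{proof}

\section{Homogenization}\label{sec-hom}

\begin{prop}\label{prop-hom}
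There is a deterministic $\sigma\in(0,\infty)$ with the following property. For $m$ a power of two, scale the plane so that $\rr_m=1$. Then for $0<r<r'$,
\[
\Cp\big(\{v:|z(v)|\le r\},\{v:|z(v)|\ge r'\}\big)\longrightarrow\frac{2\pi\sigma}{\log(r'/r)}
\]
in probability as $m\to\infty$.
\end{prop}

By monotonicity, the convergence is locally uniform in $(r,r')$.

\subsection{Subsequential limits}\label{sec-subseq}

Rescale time by $m$, so that the law of $(Z,\eta)$ is fixed. For a dyadic interval $I$, a function $f\in C(I)$ and $\ep>0$, define
\[
\Phi_m(I,f,\ep)=\inf\big\{\cE_{mI}(g):\ g\text{ on }M_{mI},\ |g(v)-f(x/m)|\le\ep\text{ for }x\in mI,\ v\in\K_x\big\}.
\]
Intervals of times are half-open, so that dyadic intervals partition the steps. The point of this definition is that $\Phi_m(I,\cdot,\cdot)$ depends only on the steps in $mI$.

Every sequence of values of $m$ has a subsequence along which, in a Skorokhod representation, the following hold almost surely. The pair $(Z,\eta)$ converges, and the rescaled walk converges to the same $Z$, by (G1). The discs shrink locally uniformly, and $\lambda_m$ converges to an absolutely continuous measure $\lambda$. Finally, $\Phi_m(I,f,\ep)$ converges in $[0,\infty]$ for a countable dense family of arguments. Fix such a subsequence and put
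\[
\Phi(I,f)=\sup_{\ep>0}\liminf_m\Phi_m(I,f,\ep)=\sup_{\ep>0}\limsup_m\Phi_m(I,f,\ep).
\]

We will interpolate between functions $f,g$ on the vertices using a Lipschitz $\chi:\C\to[0,1]$. Let $\bar\chi(e)$ be the mean of $\chi\circ z$ at the endpoints of $e$. By the product rule and convexity, on any set of tiles,
\begin{equation}\label{eq-cut}
\cE\big(\chi f+(1-\chi)g\big)^{1/2}\le\Big(\sum_e\bar\chi|\nabla f|^2+(1-\bar\chi)|\nabla g|^2\Big)^{1/2}
+2\op{Lip}(\chi)\Big(\sum_xn_x\varrho_x^2\max_{\K_x}|f-g|^2\Big)^{1/2}.
\end{equation}
The last sum may be restricted to tiles on which $\chi\circ z$ is not constant.

\begin{lem}\label{lem-affine}
There is a deterministic $\sigma\in[0,\infty)$, possibly depending on the subsequence, such that almost surely
\[
\Phi(I,p\cdot\eta)=\sigma|p|^2|\eta(I)|
\]
for all $p\in\mathbb R^2$ and dyadic $I$. Moreover, there are functions $f_m$ on the vertices of $M$ that equal $p\cdot z$ on all tiles outside $mI$, and satisfy $\sup|f_m-p\cdot z|\to0$ and $\cE_{mI}(f_m)\to\sigma|p|^2|\eta(I)|$.
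\end{lem}

\begin{proof}
\emph{Step 1: additivity.} By \eqref{eq-lip}, $\Phi(I,p\cdot\eta)\le4|p|^2\lambda(\eta(I))$. Its square root is a seminorm in $p$, so it suffices to treat countably many $p$. It is superadditive in $I$, by restriction of functions.

Take $\chi$ compactly supported in the interior of $\eta(I)$. For large $m$, vertices in its support lie only in tiles of $mI$, and so are the same in $M_{mI}$ as in $M$. Apply \eqref{eq-cut} to a near minimizer $f$ of $\Phi_m(I,p\cdot\eta,\ep)$ and to $g=p\cdot z$. Let $m\to\infty$, then $\ep\to0$, and then let $\chi$ increase to the indicator of the interior. Since $\lambda(\partial\eta(I))=0$, a diagonal argument gives functions $f_m$ as in the statement, with energy tending to $\Phi(I,p\cdot\eta)$. These can be glued across adjacent intervals. Thus $\Phi(I,p\cdot\eta)$ is additive, and it equals $\int_{\eta(I)}a_p(w)\,dw$ for some locally integrable $a_p$.

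\emph{Step 2: the density is a local function of $(h,\eta)$.} For disjoint intervals $I$, the pairs formed by $\Phi(I,\cdot)$ and the increments of $Z$ on $I$ are independent, since this holds for the walk. Their laws are invariant under dyadic shifts. Now $Z$ determines $\eta$ up to an independent rotation. So, given $(Z,\eta)$, the functionals $\Phi(I,\cdot)$ are still independent, and the conditional law of each depends only on the increments of $Z$ on $I$.

A continuous increasing process with independent increments is deterministic. Applying this conditionally to $t\mapsto\int_{\eta([0,t])}a_p$, we find measurable maps $\mathsf F_k$ such that almost surely
\begin{equation}\label{eq-localfn}
\int_{\eta([t,t+2^{-k}])}a_p=\mathsf F_k\Big(\big(Z_{t+s}-Z_t,\ p\cdot(\eta(t+s)-\eta(t))\big)_{0\le s\le2^{-k}}\Big)
\end{equation}
for dyadic $t$. We may take $\mathsf F_k$ to be the conditional median of $\Phi$, so it does not depend on $p$ and is homogeneous of degree two in its second argument.

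Modulo similarities of the plane, the joint law of $Z$, $\eta$ and the measures $a_p\,dw$ is invariant under dyadic time shifts. By continuity it is invariant under real shifts. So \eqref{eq-localfn} holds almost surely for almost every real $t$. The left side is continuous in $t$. Therefore the restriction of $a_p\,dw$ to a segment of $\eta$ is determined by that segment and the field near it, without reference to the origin of time. By Lebesgue differentiation, for almost every $w$ the value $a_p(w)$ is a function of $p$ and the germ of $(h,\eta)$ at $w$. This function is invariant under translations, and under simultaneous rotations of $p$ and the germ.

\emph{Step 3: a zero--one law.} The unparametrized curve is a function of an auxiliary whole-plane Gaussian free field, independent of $h$. The segment through $w$, up to leaving a small disc, is determined by that field in any larger disc; see \cite{MS} and \cite[Section 2]{GMS19}. Near almost every $w$, the field $h$ is absolutely continuous with respect to a Gaussian free field. The germ $\sigma$-field at a point of a pair of independent free fields is trivial. So the germ of $(h,\eta)$ at $w$ is trivial, and its law is the same for almost every $w$ and is rotation invariant. Hence $a_p(w)=\sigma|p|^2$ almost everywhere, with $\sigma$ deterministic.
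\end{proof}

\begin{lem}\label{lem-annulus}
We have $\sigma>0$, and the convergence in Proposition~\ref{prop-hom} holds almost surely along the subsequence.
\end{lem}

\begin{proof}
\emph{Step 1: upper bound.} Let $F$ be smooth, equal to $1$ near $\overline{B_r}$ and to $0$ near $B_{r'}^c$. Partition time into short intervals $I_j$, so that $\nabla F$ is within $\ep$ of a vector $p_j$ near $\eta(I_j)$. We can take $p_j=0$ whenever $\eta(I_j)$ meets $\overline{B_r}\cup B_{r'}^c$. Add to $F\circ z$ the corrections $f_m-p_j\cdot z$ of Lemma~\ref{lem-affine}. By \eqref{eq-lip}, the limiting energy tends to $\sigma\int|\nabla F|^2$ as $\ep\to0$. Now optimize over $F$.

\emph{Step 2: compactness.} Let $u_m$ be the equilibrium potential of the annulus. Extend it to $\C$ by giving $H_x$ the value at $\psi(x)$. Work on a fixed sample, and pass to a further subsequence realizing the lower limit of the energy. We may assume that $u_m\to u$ weakly in $L^2$, and that the energy measures, with the edges owned by $x$ placed at $\eta(x)$, converge to a measure $\mathfrak e$.

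Apply \eqref{eq-osc} to the segment $[w,w+t]$, with $w$ uniform in a bounded open set $O$. The set of $w$ for which it meets $\D_x$ has area at most $C\varrho_x(|t|+\varrho_x)$. Letting $m\to\infty$ and then $t\to0$ gives
\begin{equation}\label{eq-bv}
|Du|(O)\le C\big(\lambda(\overline O)\,\mathfrak e(\overline O)\big)^{1/2}.
\end{equation}
Since $\lambda$ is absolutely continuous, $u\in W^{1,1}$. The same argument applied to the $f_m$ of Lemma~\ref{lem-affine} shows that $\sigma>0$.

Next apply \eqref{eq-osc} to a circle about a point $w$ of the annulus, with radius uniform in $(s,2s)$. By the maximum principle, for small $s$,
\[
\limsup_m\ \op{osc}\{u_m(v):z(v)\in B_s(w)\}\le Cs^{-1}\big(\lambda(B_{3s}(w))\,\mathfrak e(B_{3s}(w))\big)^{1/2}.
\]
For almost every $w$ the right side is $O(s)$. In particular, for almost every $w$ we have $u_m(v_m)\to u(w)$ whenever $z(v_m)\to w$.

\emph{Step 3: blow-up.} We claim that $d\mathfrak e/dw\ge\sigma|\nabla u|^2$ almost everywhere. If not, there are $\ep,\Lambda>0$ and a set of positive area on which $d\mathfrak e/dw\le\sigma|\nabla u|^2-4\ep$ and $|\nabla u|+d\lambda/dw\le\Lambda$. Take a subset $E$ of positive area on which $\nabla u$ is very close, in terms of $\ep$ and $\Lambda$, to a fixed vector $p$.

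Let $f_m$ be as in Lemma~\ref{lem-affine} for this $p$, with $I$ so large that the interior of $\eta(I)$ contains $\overline{B_{r'}}$. Its energy measure on $\eta(I)$ converges to $\sigma|p|^2dw$. Indeed the lower bound holds on every dyadic subinterval, and the totals agree.

For almost every $w\in E$, the function $u$ is approximately differentiable at $w$, and $w$ is a Lebesgue point of the densities of $\lambda$ and $\mathfrak e$. Add to $u_m$ an affine function of $z$ with gradient $p-\nabla u(w)$, so that its limit agrees with $p\cdot z$ to first order at $w$. Call the result $u'_m$. For small $s$, its limiting energy in $B_s(w)$ is at most $(\sigma|p|^2-3\ep)\pi s^2$, by \eqref{eq-lip}. By Step 2, $|u'_m-f_m|=O(s)$ on $B_s(w)$ for large $m$, and
\[
\limsup_m\sum_{\eta(x)\in B_s(w)}n_x\varrho_x^2\max_{\K_x}|u'_m-f_m|^2=o(s^4).
\]
Apply \eqref{eq-cut} to $u'_m$ and $f_m$, with $\chi$ supported in $B_s(w)$ and equal to one on $B_{(1-\vartheta)s}(w)$. Choose $\vartheta$ small and then $s$ small. The result is a modification of $f_m$ inside $B_s(w)$, of size $O(s)$, that lowers the limiting energy by at least $\ep\pi s^2$.

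By Vitali's covering theorem we can make such modifications in finitely many disjoint discs of total area at least $|E|/2$, keeping their size as small as we wish. This gives $\Phi(I,p\cdot\eta)\le\sigma|p|^2|\eta(I)|-\ep|E|/2$, a contradiction.

Finally, $u\in W^{1,1}$ equals $1$ on $B_r$ and $0$ outside $B_{r'}$. Cauchy--Schwarz along rays gives $\int|\nabla u|^2\ge2\pi/\log(r'/r)$, which completes the lower bound.
\end{proof}

\subsection{Uniqueness of the conductivity}

To compare two scales, we need to know that an unlikely event of the walk remains unlikely near a Lebesgue-typical point. We return to unscaled time.

\begin{lem}\label{lem-contig}
Fix $L,T\ge1$. Let $A_m$ be determined by the steps in $[-Tm,Tm]$ and by $\eta|_{[-Tm,Tm]}$ modulo similarities. If $\PP[A_m]\to0$ along a sequence, then $\PP^*_{Lm}[A_m]\to0$ along that sequence.
\end{lem}

\begin{proof}
Fix a large $R$ and let $I=I_\ell(0)$, with $Rm\le\ell<2Rm$. At a cost $O(T/R)$, we may intersect $A_m$ with the event that $I$ contains $[-Tm,Tm]$. Let $\Omega$ be the event that no block $J\supsetneq I$ is unusual on account of $W_J$ or $Z(J)$. As for (R1), $\PP^*_{Lm}[\Omega^c]\to0$.

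Condition on $(h,\eta)$, the blocks, and the marks of the blocks contained in $I$. The conditional law of everything else is the same under all the measures $\PP_{Lm,n}$. On $\Omega$, with conditional probability $1-o(1)$, no block $J\supsetneq I$ is unusual. In that case \eqref{eq-rec} shows that the errors on $I$ and on its parent $\hat I$ are $O(\ell^{10\zeta})$ in conditional mean. Let $\mathcal N$ be the set of attainable values within $R\ell^{10\zeta}$ of $Z(I)$. Then $\cZ(I)\in\mathcal N$ except with conditional probability $O(1/R)+o(1)$.

Now integrate over $G_{\hat I}$ and use the area bounds of Lemma~\ref{lem-split}. On $\Omega$, for each $y\in\mathcal N$, the conditional probability that $\cZ(I)=y$ and no larger block is unusual lies between $c_R\ell^{-20\zeta}$ and $C\ell^{-20\zeta}$. Put
\[
\phi=\ell^{-20\zeta}\,\#\{y\in\mathcal N:\ A_m\text{ occurs when the steps in $I$ are }\Psi_I(y)\}\le CR^2.
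\]
The lower bound gives $\EE[\phi]\to0$. On the event $\eta([-\ell,\ell])\subset B_{\rr_b}$, the variable $\phi$ is $\cF_b$-measurable. Taking $b/m$ large in Lemmas~\ref{lem-lqg}(b) and~\ref{lem-tilt}(a), we get $\sup_n\EE_{Lm,n}[\phi]\to0$. The upper bound now gives $\limsup\PP^*_{Lm}[A_m]=O(T/R)$. Let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-hom}]
Let two subsequences as in Section~\ref{sec-subseq}, indexed by $m$ and $N$, have constants $\sigma$ and $\sigma'$. By Lemma~\ref{lem-annulus} and symmetry, it suffices to prove $\sigma'\le\sigma$.

Fix $\ep>0$. Call $J=(x,x+m]$ \emph{efficient} if for every $p$ some function equals $p\cdot z$ on all tiles outside $J$ and has $\cE_J\le(\sigma+\ep)|p|^2|\eta(J)|$. The minimal energy is a quadratic form in $p$. So by Lemma~\ref{lem-affine}, the event $A$ that $(0,m]$ is not efficient has probability tending to zero. We claim that
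\begin{equation}\label{eq-eff}
\PP^*_{Lm}[A]\to0\qquad\text{for every fixed }L\ge1.
\end{equation}

Let $F$ be the event that $\eta([0,m])$ lies in the interior of $\eta([-Tm,Tm])$. By Lemmas~\ref{lem-lqg}(b) and~\ref{lem-tilt}(a),(b), $\PP^*_{Lm}[F^c]$ is small for large $T$, uniformly in $m$. Let $F'$ be the event that no tile sharing a vertex of $M_{[-Tm,Tm]}$ with a tile of $(0,m]$ has an $\cH$-neighbor outside $[-Tm,Tm]$. This can be read from the steps in $[-Tm,Tm]$, by comparing with running minima. On $F'$, these steps and $\eta|_{[-Tm,Tm]}$ determine efficiency. Since the discs shrink, $\PP[F\setminus F']\to0$. Lemma~\ref{lem-contig}, applied to $F\cap(A\cup(F')^c)$, proves \eqref{eq-eff}.

Now take $N\gg m$ and scale so that $\rr_N=1$. Cut $(0,N]$ into intervals of length $m$, with a uniformly random offset. For an inefficient interval $(x,x+m]$, let $k\ge0$ be minimal such that $\eta([x-m,x+2m])$ lies within distance $\rr_{2^km}(x)$ of $\eta(x)$. Let $D=\op{diam}\eta([-3N,3N])$. Lemma~\ref{lem-tilt}(c), with the time origin moved to $-N$, gives
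\[
\EE\Big[D^{-2}\sum_{\text{inefficient}}|\eta([x-m,x+2m])|\Big]\le\frac Cm\sum_{k\ge0}2^km\ \PP^*_{2^km}\big[A\cap\{\text{the index at $0$ is }k\}\big]^c.
\]
By Lemmas~\ref{lem-lqg}(b) and~\ref{lem-tilt}(a), the probabilities on the right decay faster than any power of $2^{-k}$, uniformly in $m$. Each tends to zero by \eqref{eq-eff}. So the right side tends to zero as $m\to\infty$, uniformly in $N$.

Use Lemma~\ref{lem-weights} to choose $\ell$, and then fix $m\ge\ell$ large. By \eqref{eq-overlap} and Proposition~\ref{prop-discs}(c), for large $N$ the sum of $n_x\varrho_x^2$ over inefficient and incomplete intervals is at most $\ep$ with probability at least $1/2$.

Fix a unit vector $p$. Use the minimizing function on each efficient interval, and $p\cdot z$ elsewhere. By the maximum principle, the resulting function differs from $p\cdot z$ by an amount tending uniformly to zero as $N\to\infty$. With probability at least $1/2$, its energy on $(0,N]$ is at most $(\sigma+\ep)|\eta([0,N])|+4\ep$. Comparing with Lemma~\ref{lem-affine} for the second subsequence and letting $\ep\to0$ gives $\sigma'\le\sigma$.
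\end{proof}

\section{Proofs of main theorems}\label{sec-proofs}

We now scale the plane so that $\rr_1=1$. By scaling and Lemma~\ref{lem-weights}, both $\max_{v\in V_N}|z(v)|$ and $\min_{v\notin V_N}|z(v)|$ are of order $\rr_N$. By the law of large numbers,
\begin{equation}\label{eq-radius}
\log\rr_N/\log N\to1/(\gamma a)=2/(4-\gamma^2).
\end{equation}

\subsection{Potentials}

Call $u\ge0$ a \emph{potential} if two conditions hold. First, each nonempty set $\{u\ge s\}$ with $s>0$ is finite, connected and contains $\rho$. Second,
\begin{equation}\label{eq-clip}
\cE\big((u\wedge t)\vee s\big)\le t-s\qquad\text{for }0\le s<t.
\end{equation}
We use two examples. One is the Green's function $g_B$ of the walk started at $\rho$ and killed on leaving a finite set $B$, divided by the degree. The other is the resolvent
\[
G_n(v)=\sum_{k\ge0}(1-1/n)^{k+1}p_k(\rho,v)/\deg v.
\]
Both are subharmonic off $\rho$, and both satisfy $\cE(u,f)\le f(\rho)$ for finitely supported $f\ge0$. These facts give the two conditions. Note that \eqref{eq-clip} implies $|\nabla u|\le1$. It also implies that if $u\ge t$ on $U$ and $u\le s$ on $U'$, then $t-s\le\cR(U\leftrightarrow U')$.

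Put
\[
u^{(i)}=\sup\{u(v):|z(v)|\ge e^i\},\qquad E_i=\sum_{e^{i-2}\le|\eta(x)|\le e^{i+3}}\frac{n_x\varrho_x^2}{|\eta(x)|^2}.
\]
Choose a finite random $i_0$ so large that $|z(\rho)|<e^{i_0-1}$ and the exceptional discs in Proposition~\ref{prop-discs}(e), as well as those with $|x|<2$, lie in $B_{e^{i_0-3}}$. For $i\ge i_0$, each term of $E_i$ is at most $4q_x$. Also $u(\rho)-u^{(i_0)}$ is bounded by a finite random variable not depending on $u$.

\begin{lem}\label{lem-lasso}
For each potential $u$ and $i\ge i_0$, there is a vertex set that meets every path from $\{|z|\le e^{i-1}\}$ to $\{|z|\ge e^i\}$, and on which $u\ge u^{(i)}-CE_i$. Moreover $u^{(i)}-u^{(i+1)}\le CE_i$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the union of a circle about $0$ with radius uniform in $(e^{i-1},e^i)$ and a radial segment from radius $e^{i-1}$ to $e^{i+2}$ with uniform angle. It can meet only discs counted in $E_i$, and it meets $\D_x$ with probability at most $C\varrho_x/|\eta(x)|$. The graph $\Gamma^M$ has the separation property and contains a vertex with $|z|\ge e^{i+1}$.

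Let $t=C'E_i$ with $C'$ large. We may assume $t<u^{(i)}$. Then $\Gamma^M$ meets $\{u\ge u^{(i)}\}$, because that set connects $\rho$ to $\{|z|\ge e^i\}$. Truncate $u$ to $[u^{(i)}-t,u^{(i)}]$. By \eqref{eq-osc} and \eqref{eq-clip}, the mean oscillation of the truncated function on $\Gamma^M$ is at most $C\sqrt{E_it}<t$. So for some $\Gamma$ we have $u>u^{(i)}-t$ on all of $\Gamma^M$. Both claims follow.
\end{proof}

\begin{prop}\label{prop-res}
In probability, $g_{V_N}(\rho)/\log N\to1/(\pi\sigma(4-\gamma^2))$.
\end{prop}

\begin{proof}
Let $u=g_B$ with $B=\{|z|<e^T\}$. By \eqref{eq-radius} and monotonicity, it suffices to show $u(\rho)/T\to1/(2\pi\sigma)$.

Fix $j$. Let $R_i$ be the resistance between $\{|z|\le e^i\}$ and $\{|z|\ge e^{i+j}\}$. Call $i$ \emph{typical} if $|R_i-j/(2\pi\sigma)|\le1$. By Proposition~\ref{prop-hom}, with probability tending to one as $k\to\infty$, all $i$ with $\rr_{2^k}\le e^i\le\rr_{2^{k+1}}$ are typical. The variables $\log(\rr_{2^{k+1}}/\rr_{2^k})$ are i.i.d.\ and integrable. Hence the number of atypical $i\in[0,T]$ is $o(T)$ in probability.

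Annuli with $i\ge i_0$, spaced $j+1$ apart, involve disjoint sets of edges. The series law gives
\[
u(\rho)\ge\Big(\frac T{j+1}-o(T)\Big)\Big(\frac j{2\pi\sigma}-1\Big).
\]

For the upper bound, Lemma~\ref{lem-lasso} and superharmonicity give $u\ge u^{(i+1)}-CE_{i+1}$ on $\{|z|\le e^i\}$, for $i_0\le i<T$. Therefore
\[
u^{(i+1)}-u^{(i+j)}\le R_i+CE_{i+1}.
\]
Sum this over $i$ spaced $j-1$ apart. For atypical $i$, and for the last incomplete range, use $u^{(k)}-u^{(k+1)}\le CE_k$ instead.

By \eqref{eq-overlap}, the terms of each $E_k$ with $\ell(x)\le\ell$ total at most $C\ell^2$. With probability tending to one, all tiles involved have $|x|\le e^{CT}$. So the remaining terms total at most a random variable $S$ with $\EE[S]\le C\ell^{-\alpha}T$, by Proposition~\ref{prop-discs}(d). Thus
\[
u(\rho)\le\frac T{j-1}\Big(\frac j{2\pi\sigma}+1+C\ell^2\Big)+S+o(T).
\]
Let $T\to\infty$, then $j\to\infty$, and then $\ell\to\infty$.
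\end{proof}

\subsection{Exit times and return probabilities}

In the next two lemmas, a bound holds \emph{tightly} if for every $\ep>0$ there is a constant $A$ for which it holds with probability at least $1-\ep$, for all large values of the parameter.

\begin{lem}\label{lem-square}
Tightly, every potential satisfies
\[
\sum_v\deg(v)\Big(\big(u(v)-\sup_{V_N^c}u\big)^+\Big)^2\le AN.
\]
\end{lem}

\begin{proof}
Apply Lemmas~\ref{lem-lqg}(b) and~\ref{lem-tilt}(b) with $b=t/\sqrt L$. They give
\[
\PP\Big[\max_{|y|\le t/L}|\eta(y)|\ge e^{-3}\min_{|y|\ge t}|\eta(y)|\Big]\le CL^{-c}.
\]
Take $t=2^{-k}N$ and $L=2^kL_0$, and sum over $k$. If $L_0$ is large, then with probability close to one, summing Lemma~\ref{lem-lasso} over scales gives, for all $k\ge1$ and $v\notin V_{2^{-k}N}$,
\[
u(v)-\sup_{V_N^c}u\le L_0+C\sum_{2\vee(4^{-k}N/L_0)\le|x|\le L_0N}q_x.
\]
The same bound without the lower cutoff $4^{-k}N/L_0$ holds for every $v$. The right side has mean at most $C_{L_0}k$. By Markov's inequality, tightly and for all $k$ with $2^k\le2N$, it is at most $A2^{k/4}$, while $\vol(V_{2^{1-k}N})\le A2^{-3k/4}N$. Sum over $k$. The vertices of $V_1$ contribute only $O(\log^2N)$.
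\end{proof}

Decomposing at the last visit to $U$ and using reversibility, we get for finite $U$ disjoint from $U'$
\begin{equation}\label{eq-cap}
\sum_{v\in U}\deg(v)\,\mathbf P_v[X\text{ hits $U'$ by time }t]\le t\,\Cp(U,U').
\end{equation}

\begin{lem}\label{lem-exit}
\begin{enumerate}
\item[(a)] Both $\tau_{V_N}$ and $\mathbf E_\rho[\tau_{V_N}]$ are of order $N$.
\item[(b)] Tightly, every potential $u$ and $s\ge0$ with $\vol\{u>s\}\le n$ satisfy $\sup_{V_{An}^c}u\le s+A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The upper bounds follow from Lemma~\ref{lem-square} for $g_{V_N}$ and Cauchy--Schwarz. For the lower bounds, Proposition~\ref{prop-hom} provides $L$ such that $\Cp(V_m,V_{Lm}^c)\le1$ with probability at least $1-\ep$, for all large $m$. Apply \eqref{eq-cap} and average over the starting points $\psi(y)$, $|y|\le m$. Each vertex $v$ occurs at most $C_0\deg v$ times. By stationarity,
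\[
\PP[\tau_{V_{(L+1)m}}\le t]\le\ep+C_0t/m.
\]

(b) Let $m=\lceil4C_0n\rceil$. Let $i$ be minimal with $V_m\subset\{|z|\le e^{i-1}\}$. Then $e^i$ is of order $\rr_m$, so $E_i$ is tight by Proposition~\ref{prop-discs}(d). With probability close to one, $\{|z|\le e^i\}\subset V_{Lm}$ for a large constant $L$. By (a) and stationarity there is $L'$ such that, with probability close to one, at least $m$ of the times $|y|\le m$ satisfy $\mathbf E_{\psi(y)}[\tau_{V_{Lm}}]\le L'm$. At most $C_0n$ of these times have $u(\psi(y))>s$. So the remaining vertices $\psi(y)$ form a set $U$ with $\vol(U)\ge m/(2C_0)$, on which $u\le s$.

Let $U'$ be the set from Lemma~\ref{lem-lasso}. We may assume $u^{(i)}-CE_i>s$, so that $U'$ is disjoint from $U$. From any point of $U$, the walk hits $U'$ by time $2L'm$ with probability at least $1/2$. Hence $\Cp(U,U')\ge1/(8C_0L')$ by \eqref{eq-cap}. By \eqref{eq-clip}, $u^{(i)}-CE_i-s\le8C_0L'$. Finally $\sup_{V_{Lm}^c}u\le u^{(i)}$.
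\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-return} and~\ref{thm-exit}]
Since $\sum_vG_n(v)\deg v\le n$, Lemma~\ref{lem-exit}(b) applies to $G_n$ with $s=1$. Use the inequality $u^2\le2tu+((u-t)^+)^2$, with $t=\sup_{V_{An}^c}G_n$, together with Lemma~\ref{lem-square}. This shows that $n^{-1}\sum_vG_n(v)^2\deg v$ is tight. On the other hand, even return probabilities are nonincreasing, so
\[
\sum_vG_n(v)^2\deg v=\sum_{k\ge0}(k+1)(1-1/n)^{k+2}\frac{p_k(\rho,\rho)}{\deg\rho}\ge cn^2\,\frac{p_{2n}(\rho,\rho)}{\deg\rho}.
\]
This is the upper bound in Theorem~\ref{thm-return}. Reversibility and Cauchy--Schwarz give, for every $B$,
\[
\mathbf P_\rho[X_n\in B]^2\le\vol(B)\,p_{2n}(\rho,\rho)/\deg\rho.
\]
This proves the second bound in Theorem~\ref{thm-exit}. Taking $B=V_{An}$ and using Lemma~\ref{lem-exit}(a), it also proves the lower bound in Theorem~\ref{thm-return}.

If $\vol(B)\le n$, apply Lemma~\ref{lem-exit}(b) to $g_B$ with $s=0$. Lemma~\ref{lem-square} and Cauchy--Schwarz then bound $\mathbf E_\rho[\tau_B]=\sum_{v\in B}g_B(v)\deg v$ by a constant times $n$.
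\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-green}]
For finite $B\ni\rho$, the Markov property gives
\begin{equation}\label{eq-compare}
\mathbf P_\rho[\tau_B>n]\,\Gr_n\le\deg(\rho)\,g_B(\rho),\qquad \mathbf P_\rho[\tau_B\le n]\,\deg(\rho)\,g_B(\rho)\le\Gr_n.
\end{equation}
Take $B=V_{n^{1\pm\ep}}$. The first limit then follows from Proposition~\ref{prop-res} and Lemma~\ref{lem-exit}(a).

For the second limit, recall that $\cR(\rho\leftrightarrow\cB_r^c)=g_{\cB_r}(\rho)$. We have $\vol(\cB_r)=r^{d_\gamma+o(1)}$ in probability, by \cite{DG} and the $O(\log r)$ bound on degrees in $\cB_r$ from \cite[Section 4.2]{GM}. So Theorem~\ref{thm-exit} and \eqref{eq-compare}, with $n=r^{d_\gamma+\ep}$, give the upper bound.

The subgraph of $\cG$ induced by $[-N,N]$ has diameter at most $N^{1/d_\gamma+o(1)}$ in probability; this is the identification in \cite{GP} of the distance exponent of \cite{GHS19}. With probability tending to one, $[-N,N]$ lies in a good block of length at most $N^{1+\delta}$. By Lemma~\ref{lem-local}(a) and (G1), $V_N$ then has diameter at most $N^{1/d_\gamma+O(\delta)}$ in $M$. This statement does not involve the coupling, and $\delta$ is arbitrarily small. Hence $V_{r^{d_\gamma-\ep}}\subset\cB_r$ with probability tending to one, and Proposition~\ref{prop-res} gives the lower bound.
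\end{proof}

\subsection{Displacement on the UIPT}

\begin{lem}\label{lem-diam}
On the UIPT, $N^{-1/4}\op{diam}(V_N)$ is tight.
\end{lem}

\begin{proof}
Consider a critically percolated Boltzmann triangulation with simple monochromatic boundary of length of order $\sqrt n$. It is encoded by a walk in the quadrant with the same steps and gluing rule as the UIPT \cite{BHS}. Given its length, this walk is uniform among quadrant walks with the prescribed endpoints.

Rescale time by $n$, the walk by $\sqrt n$, and distances by $n^{1/4}$. By \cite[Theorem 1.2]{GHS21}, the walk and the curve of active edges converge jointly. The limits are a Brownian excursion in the quadrant and a space-filling SLE$_6$ on the Brownian disk, parametrized by area. The convergence of the curve is uniform.

Fix $\ep>0$. We choose constants in turn so that each of the following statements fails with probability at most $\ep$ for large $n$. Choose $t_0$ so that the duration exceeds $3t_0$, and pick $t$ uniformly in $[t_0,2t_0]$. Condition on the walk outside a short interval about $t$. Inside it, the walk is a bridge with displacement of diffusive size, and the quadrant constraint is unlikely to matter. By the local limit theorem, the steps in a much shorter interval $I$ centered at $t$ can be coupled to agree with i.i.d.\ steps.

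The limiting curve is continuous and visits its position at time $t$ only once. So for some $c>0$, the ball of radius $3cn^{1/4}$ about the active edge at time $t$ meets only edges indexed by the middle half of $I$. For some $c'>0$, all edges within $c'n$ steps of time $t$ lie within distance $cn^{1/4}$ of that active edge. The paths realizing these distances lie in $M_I$, and so they map to paths in the coupled UIPT. Take $n=\lceil 2N/c'\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-uipt}]
Lemmas~\ref{lem-exit}(a) and~\ref{lem-diam} show that $n^{-1/4}\max_{k\le n}\op{dist}(\rho,X_k)$ is tight. By the scaling limit for hull volumes \cite[Theorem 2]{CL} and Euler's formula, $r^{-4}\vol(\cB_r)$ is tight. Theorem~\ref{thm-exit}, applied to balls of radius $\ep n^{1/4}$, therefore gives the lower bound on $\op{dist}(\rho,X_n)$. Inverting these bounds shows that $\tau_{\cB_r}$ is of order $r^4$. This also gives the lower bound on its quenched mean, and the upper bound follows from Theorem~\ref{thm-exit}.
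\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BC} I. Benjamini and N. Curien. Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{BG} N. Berestycki and E. Gwynne. Random walks on mated-CRT planar maps and Liouville Brownian motion. \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{BHS} O. Bernardi, N. Holden and X. Sun. Percolation on triangulations: a bijective path to Liouville quantum gravity. \emph{Mem. Amer. Math. Soc.} 289 (2023).
\bibitem{CL} N. Curien and J.-F. Le Gall. Scaling limits for the peeling process on random maps. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017).
\bibitem{DM} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368 (1986).
\bibitem{DG} J. Ding and E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374 (2020).
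\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).
\bibitem{FM} I. Fonseca and S. M\"uller. Quasi-convex integrands and lower semicontinuity in $L^1$. \emph{SIAM J. Math. Anal.} 23 (1992).
\bibitem{GHM} E. Gwynne, N. Holden and J. Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.} 48 (2020).
\bibitem{GHS19} E. Gwynne, N. Holden and X. Sun. A distance exponent for Liouville quantum gravity. \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{GHS20} E. Gwynne, N. Holden and X. Sun. A mating-of-trees approach for graph distances in random planar maps. \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{GHS21} E. Gwynne, N. Holden and X. Sun. Joint scaling limit of site percolation on random triangulations in the metric and peanosphere sense. \emph{Electron. J. Probab.} 26 (2021).
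\bibitem{GH} E. Gwynne and T. Hutchcroft. Anomalous diffusion of random walk on random planar maps. \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{GM} E. Gwynne and J. Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. \emph{Ann. Probab.} 49 (2021).
\bibitem{GMS19} E. Gwynne, J. Miller and S. Sheffield. Harmonic functions on mated-CRT maps. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{GMS21} E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity. \emph{Ann. Probab.} 49 (2021).
\bibitem{GP} E. Gwynne and J. Pfeffer. External diffusion-limited aggregation on a spanning-tree-weighted random planar map. \emph{Ann. Probab.} 49 (2021).
\bibitem{Hol} N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501.
\bibitem{HS} N. Holden and X. Sun. SLE as a mating of trees in Euclidean geometry. \emph{Comm. Math. Phys.} 364 (2018).
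\bibitem{HWWM} W. Huang, R. Wang, Y. Wu and D. Meng. Le Gall's metric conjecture for circle packings of uniform simple triangulations. arXiv:2612.01876.
\bibitem{KMSW} R. Kenyon, J. Miller, S. Sheffield and D. Wilson. Bipolar orientations on planar maps and SLE$_{12}$. \emph{Ann. Probab.} 47 (2019).
\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).
\bibitem{Lee} J. R. Lee. Conformal growth rates and spectral geometry on distributional limits of graphs. \emph{Ann. Probab.} 49 (2021).
\bibitem{MS} J. Miller and S. Sheffield. Imaginary geometry IV. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{OAI} OpenAI. A linear clock for random walk on tree-weighted planar maps; Random walks on critical FK--Ising maps and Liouville Brownian motion; Spectral convergence for critical FK--Ising planar maps. Preprints, github.com/openai/math (2026).
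\bibitem{RV} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).
\bibitem{Ric} W. Richter. Multi-dimensional local limit theorems for large deviations. \emph{Theory Probab. Appl.} 3 (1958).
\bibitem{Wil} D. Williams. Path decomposition and continuity of local time for one-dimensional diffusions, I. \emph{Proc. London Math. Soc.} 28 (1974).
\end{thebibliography}

\end{document}
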